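\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bY}{\mathbf Y}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{Smooth entropy and pressure metrics in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that topological entropy is $C^\infty$ along every smooth family of nonpositively curved rank one metrics on a closed manifold. We prove the same for the Hilbert entropy of closed convex projective manifolds of rank one, which need not be strictly convex. In both settings we construct a pressure form and describe its null vectors. In the second this yields Riemannian pressure metrics.
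\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we study how entropy depends on a geometric structure whose geodesic flow is not uniformly hyperbolic. Katok, Knieper, Pollicott and Weiss \cite{KKPW} proved that entropy is smooth along smooth families of negatively curved metrics on a closed manifold. Bridgeman, Canary, Labourie and Sambarino \cite{BCLS} proved analyticity, and built pressure metrics, for strictly convex projective structures. We show that smoothness and the pressure form survive when zero curvature, or segments in the boundary of the convex domain, are allowed.

The obstacle is the loss of structural stability. In the uniformly hyperbolic case nearby flows are reparametrizations of one another, so they share a finite Markov coding. This fails when flat strips can appear or disappear. If the fundamental group contains $\mathbb Z^2$, then none of the flows in question is Anosov.

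Our starting point is the method of Bray, Canary, Kao and Martone \cite{BCKM} for cusped Hitchin representations. They fix one \emph{countable} Markov shift, whose long letters record excursions into the cusps, and let the deformation act only on the roof function. We follow this plan, with excursions away from a fixed rank one closed geodesic in place of cusp excursions. Two things must be added. First, we need a coding of the fundamental group which remains valid after the geometry is deformed. Second, the roof function is no longer visibly differentiable in a H\"older norm. We show instead that the derivatives of the length of an excursion grow polynomially, whereas long excursions are exponentially rare.

\smallskip

Let $M$ be a closed manifold of dimension at least two, with universal cover $X$ and deck group $\Gamma$. Let $T$ be a smooth manifold, possibly with boundary. A geodesic in nonpositive curvature has \emph{rank one} if it has no non-zero parallel perpendicular Jacobi field, and a metric has rank one if some geodesic does. By rank rigidity, this holds unless $X$ is a Riemannian product or a symmetric space of higher rank, see \cite{Ballmann}.

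\begin{theorem}\label{main}
If $\{g_t\}_{t\in T}$ is a smooth family of nonpositively curved rank one metrics on $M$, then the topological entropy of the geodesic flow of $g_t$ is a $C^\infty$ function of $t$.
\end{theorem}

A smooth family of \emph{convex projective structures} on $M$ is a smooth family of diffeomorphisms $D_t$ from $X$ onto properly convex domains $\Omega_t\subset\mathbb P(V)$, equivariant for representations $\rho_t:\Gamma\to\mathsf{SL}^\pm(V)$. We choose $\rho_t$ to preserve a convex cone $\cC_t$ over $\Omega_t$. A structure has \emph{rank one} if its domain is irreducible and is not a symmetric domain of higher rank. This includes the strictly convex structures, and also the examples in \cite{Benoist4,BV}, whose fundamental groups are not hyperbolic.

Fix $o\in X$. We consider three length functions on $\Gamma$:
\begin{itemize}
\item[(R)] $L_t(\gamma)=d_{g_t}(o,\gamma o)$, for a family as in Theorem \ref{main};
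\item[($\omega_1$)] $L_t(\gamma)=\log\|\rho_t(\gamma)\|$, for a smooth family of rank one convex projective structures;
\item[($\omega_H$)] $L_t(\gamma)$ is the Hilbert distance from $D_t(o)$ to $D_t(\gamma o)$, for such a family.
\end{itemize}
The \emph{entropy} $h(t)$ is the critical exponent of $\sum_\gamma e^{-sL_t(\gamma)}$. In case (R) it equals the topological entropy \cite{Manning}, and in case ($\omega_H$) it is the volume entropy of the Hilbert metric. With $B_t(r)=\{\gamma:1\le L_t(\gamma)\le r\}$, the \emph{intersection} and \emph{renormalized intersection} are
$$I(t,u)=\lim_{r\to\infty}\frac1{\#B_t(r)}\sum_{\gamma\in B_t(r)}\frac{L_u(\gamma)}{L_t(\gamma)},\qquad J(t,u)=\frac{h(u)}{h(t)}I(t,u).$$
A bounded change of $L_t$ affects none of these quantities. The next result contains Theorem \ref{main}.

\begin{theorem}\label{smooth}
In each of the three cases, $h$ is $C^\infty$ on $T$. On a neighborhood of the diagonal of $T\times T$, the functions $I$ and $J$ are defined and $C^\infty$, and $J\ge1$.
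\end{theorem}

The \emph{pressure form} $\PP$ at $t$ is the Hessian of $J(t,\cdot)$ at $t$. It is a smooth non-negative symmetric $2$-tensor on $T$. In case (R) its null vectors are described by an X-ray transform.

\begin{theorem}\label{xray}
In case {\rm(R)}, let $v$ be tangent to $T$ at $t$ and put $\dot g=\mathrm D_vg$. Then $\PP(v,v)=0$ if and only if $\dot g(c',c')$ has average $-2\mathrm D_vh/h(t)$ along every unit speed rank one closed geodesic $c$ of $g_t$.
\end{theorem}

In the projective cases, the derivative of $\rho_t$ along $v$ defines a class $[v]\in H^1(\Gamma,\mathfrak{sl}(V))$.

\begin{theorem}\label{nondeg}
Let $v$ be tangent to $T$ at $t$. Then $\PP^{\omega_1}(v,v)=0$ if and only if $[v]=0$. If $\Omega_t$ is not an ellipsoid, the same holds for $\PP^{\omega_H}$.
\end{theorem}

So whenever $v\mapsto[v]$ is injective, $\PP^{\omega_1}$ is a smooth Riemannian metric on $T$, and so is $\PP^{\omega_H}$ away from the hyperbolic structures. Both are invariant under mapping classes which preserve the family, since $h$ and $I$ are.

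We do not claim that entropy is analytic in analytic families. Nor do we determine the kernel of the X-ray transform in Theorem \ref{xray}.

\subsection*{Historical remarks}
In negative curvature, Katok, Knieper and Weiss \cite{KKW} computed the first derivative of entropy, and Schapira and Tapie \cite{ST} proved $C^1$ regularity for a large class of non-compact manifolds. Guillarmou, Knieper and Lefeuvre \cite{GKL} studied the pressure metric on spaces of negatively curved metrics.

In rank one, entropy is locally Lipschitz by \cite{Manning}. Knieper \cite{Knieper} proved uniqueness of the measure of maximal entropy, which is the natural input for first order results. Equilibrium states and countable codings for a \emph{fixed} rank one metric appear in \cite{BCFT,LP}. The corresponding projective theory is due to Bray \cite{Bray}, Islam \cite{Islam} and Blayac \cite{Blayac}. Reyes and Wang \cite{RW} study related regularity questions for relatively Anosov groups, a class which excludes the diagonalizable $\mathbb Z^2$ subgroups of \cite{Benoist4}. We know of no earlier result which gives a second derivative of entropy in the generality of Theorem \ref{smooth}.

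Our coding uses the exact projections of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}. Lemma \ref{gap} is a weighted version of Yang's growth gap \cite{Yang}, and the safe positions of Section \ref{coding} are two-sided Pliss times. The proof of Theorem \ref{nondeg} adapts the log-type argument of \cite{BCLS}, and passes to the adjoint representation as in \cite{BCKM}.

\section{Background}

\subsection{Standing hypotheses}\label{hyp}
We isolate five properties, which are verified in Sections \ref{riem} and \ref{proj}. All our statements are local. So we fix $t_0$, take $T$ to be a closed box containing $t_0$, and shrink it when necessary.

Suppose that $X$ carries $\Gamma$-invariant geodesic metrics $d_t$, and that any two points are joined by a preferred unoriented $d_t$-geodesic $[x,y]_t$. We require that translates and subsegments of preferred geodesics be preferred. We drop the subscript when $t=t_0$.

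\begin{itemize}
\item[(A1)] $d_t/d\to1$ uniformly as $t\to t_0$.
\item[(A2)] There is a preferred $d$-geodesic line $A:\R\to X$ whose stabilizer is generated by an element $w$ translating it by $\lambda>0$. No other translate of $A$ is invariant under a non-trivial power of $w$. There are a $1$-Lipschitz function $\pi:X\to\R$, with $\pi(A(s))=s$ and $\pi(wx)=\pi(x)+\lambda$, and a constant $C\ge1$, such that $[y,z]$ passes within $C$ of $A(s)$ whenever $\pi(y)\le s-C$ and $\pi(z)\ge s+C$.
\end{itemize}

Put $o=A(0)$, $|\gamma|=d(o,\gamma o)$ and $R=8C+1$. Given an integer $G\ge3$, a path \emph{crosses the gate} $\gamma\in\Gamma$ if it passes within $d$-distance $R$ of the points $\gamma A(4Cj)$, $-G\le j\le G$, in this order. A set $\cB\subset\Gamma$ is \emph{$G$-gated at $t$} if, for all $b_1,\dots,b_n\in\cB$, the segment $[o,b_1\cdots b_no]_t$ crosses the gates $b_1$, $b_1b_2$, \dots, $b_1\cdots b_{n-1}$ one after another.

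The functions $L_t:\Gamma\to\R$ are smooth in $t$, vanish at the identity, and satisfy the following, uniformly in $t$.

\begin{itemize}
\item[(A3)] $c|\gamma|-O(1)\le L_t(\gamma)\le|\gamma|/c$ for some $c>0$, and
$$L_t(\gamma\gamma')\le L_t(\gamma)+L_t(\gamma')+O(1).$$
If $d_t(o,\gamma o)+d_t(o,\gamma'o)\le d_t(o,\gamma\gamma'o)+r$, then the reverse inequality holds with an error depending only on $r$.
\item[(A4)] For each $j$ there is $N_j$ with $\|t\mapsto L_t(\gamma)\|_{C^j}\lesssim(1+|\gamma|)^{N_j}$. Moreover $|L_t(\gamma)-L_u(\gamma)|\lesssim|t-u|\,|\gamma|$.
\item[(A5)] There are $G$ and $\theta\in(0,1)$ with the following property, for $t$ near $t_0$. If $\cB$ is $G$-gated at $t$, $x$ is a product of $n$ elements of $\cB$, and $y,y',z,z'$ are possibly empty products of elements of $\cB$, then
$$|L_t(yxz)-L_t(y'xz)-L_t(yxz')+L_t(y'xz')|\lesssim\theta^n.$$
\end{itemize}

\subsection{Projections}
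Let $\bY=\Gamma A$. For $Y=\gamma A$ put $\pi_Y=\pi\circ\gamma^{-1}$, which is well defined up to an additive constant.

\begin{lemma}\label{projlemma}
\begin{enumerate}
\item If $y',z'$ lie in this order on $[y,z]$ and $\pi(z')-\pi(y')>4C$, then $\pi(z)-\pi(y)\ge\pi(z')-\pi(y')-8C$.
\item The sets $\pi_Y(Z)$, for distinct $Y,Z\in\bY$, have uniformly bounded diameter.
\item If $Y\ne Z$ and $x\in X$, then $\pi_Y(x)$ is within $3C$ of $\pi_Y(Z)$, or $\pi_Z(x)$ is within $3C$ of $\pi_Z(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in[y,z]$ and $s=\max(\pi(y),\pi(z))+C$. If $\pi(p)\ge s+C$, then both $[y,p]$ and $[p,z]$ pass within $C$ of $A(s)$, so $\pi(p)\le s+3C$. With the symmetric estimate, $\pi(p)$ is within $4C$ of the interval between $\pi(y)$ and $\pi(z)$. Applying this to $y'\in[y,z']$ and $z'\in[y',z]$ gives (1).

Only finitely many lines of $\bY$ meet the $C$-ball about $o$. If $\pi(Z)$ is long, many of the lines $w^jZ$ meet this ball. Then two of them coincide, so $Z=A$. This gives (2).

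Suppose that $\pi_Y(x)$ is more than $3C$ from $\pi_Y(Z)$, and let $z\in Z$ be closest to $x$. By (A2), some $q\in[x,z]$ is within $C$ of $Y$ and has $|\pi_Y(q)-\pi_Y(z)|>C$. Hence $d(x,Y)<d(x,Z)$. This cannot also hold with $Y$ and $Z$ exchanged, which gives (3).
\end{proof}

Let $d^\pi_Y(W,Z)$ be the diameter of $\pi_Y(W)\cup\pi_Y(Z)$. For some $\Theta$, the following \emph{projection axioms} hold. We have $d^\pi_Y(Z,Z)\le\Theta$. For distinct $W,Y,Z$, at most one of $d^\pi_Y(W,Z)$ and $d^\pi_W(Y,Z)$ exceeds $\Theta$. For fixed $W,Z$, only finitely many $Y$ have $d^\pi_Y(W,Z)>\Theta$. The first two follow from Lemma \ref{projlemma}. The third holds because every such $Y$ passes within $C$ of a fixed segment from $W$ to $Z$.

\begin{theorem}[{Bestvina--Bromberg--Fujiwara--Sisto \cite[Thm.~4.1]{BBFS}}]\label{bbfs}
If a $\Gamma$-invariant system of projections satisfies the projection axioms, then there is a $\Gamma$-invariant system of symmetric functions $d_Y$ on $(\bY\setminus\{Y\})^2$ such that $|d_Y-d^\pi_Y|\le2\Theta$ and
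$$d_Y(W,Z)>11\Theta\quad\Longrightarrow\quad d_Z(W,\cdot)=d_Z(Y,\cdot).$$
\end{theorem}

Call $W,W'\ne A$ equivalent if $d_A(W,\cdot)=d_A(W',\cdot)$. Equivalent lines have nearby projections to $A$, so $\langle w\rangle$ acts freely on the classes. In each orbit choose a class containing a line whose projection meets $[0,\lambda]$, and give it the value $0$. We obtain a function $e:\bY\setminus\{A\}\to\mathbb Z$, constant on classes, and a constant $\Theta_1$ with
\begin{equation}\label{edef}
e(wZ)=e(Z)+1,\qquad\pi(Z)\subset[\lambda e(Z)-\Theta_1,\lambda e(Z)+\Theta_1].
\end{equation}
For $Y=\gamma A$ and $W,Z\ne Y$, put $Y(W,Z)=e(\gamma^{-1}Z)-e(\gamma^{-1}W)$. By Theorem \ref{bbfs} there is $m_0$ such that
\begin{equation}\label{exact}
|Y(W,Z)|\ge m_0\quad\Longrightarrow\quad Z(W,Y)=0\ \text{ and }\ W(Y,Z)=0.
\end{equation}
We enlarge $m_0$ so that $\lambda m_0\ge\Theta_1+8C$.

\subsection{Thermodynamic formalism}
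Consider the one-sided full shift $\sigma$ on a finite alphabet. Let $\operatorname{var}_k\psi$ be the largest variation of $\psi$ on a cylinder of length $k$. For $\vartheta\in(0,1)$ put
$$|\psi|_\vartheta=\sup_{k\ge1}\vartheta^{-k}\operatorname{var}_k\psi,\qquad\|\psi\|=\sup|\psi|+|\psi|_\vartheta.$$
We write $S_N\psi$ for ergodic sums and $P$ for pressure, and use the standard theory in \cite{PP}. We need constants which do not depend on the alphabet. The following lemma is proved in the appendix.

\begin{lemma}\label{uniform}
Let $\phi$ be real with $|\phi|_\vartheta\le B$. Let $\mu$ be its equilibrium state and $\cL\psi(\omega)=\sum_be^{g(b\omega)}\psi(b\omega)$ its normalized transfer operator. With constants depending only on $B$ and $\vartheta$:
\begin{enumerate}
\item $g=\phi-P(\phi)+O(1)$ and $|g|_\vartheta=O(1)$;
\item $\|\cL^j\psi-\int\psi\,d\mu\|\lesssim\kappa^j\|\psi\|$ for some $\kappa<1$;
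\item $\psi\mapsto P(\phi+\psi)-P(\phi)$ extends to a bounded holomorphic function on a ball $\|\psi\|<r$.
\end{enumerate}
\end{lemma}

We also use the Landau--Kolmogorov inequality on a fixed box:
\begin{equation}\label{interp}
\|F\|_{C^j}\lesssim\|F\|_{C^0}^{1/2}\,\|F\|_{C^{2j}}^{1/2}.
\end{equation}

\section{A coding which survives deformation}\label{coding}

Throughout this section, $h=h(t_0)$ and $L=L_{t_0}$.

\begin{proposition}\label{code}
Fix $G\ge3$. After shrinking $T$, there are sets $\cB\subset\cH\subset\Gamma$, a finite set $F$ and $\epsilon>0$ with the following properties.
\begin{enumerate}
\item $\cB$ freely generates a monoid $\cN$, and is $G$-gated at every $t\in T$.
\item $\sum_{x\in\cH}e^{-hL(x)+\epsilon|x|}<\infty$.
\item Every $\gamma\in\Gamma$ has the form $fyxzf'$, where $f,f'\in F$, $y,z\in\cH\cup\{1\}$, $x\in\cN$, and $L_t(\gamma)=L_t(y)+L_t(x)+L_t(z)+O(1)$ for all $t\in T$.
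\item $\cN$ lies in a monoid $\cM$ such that $\Gamma=F\cM F$, and $[x^{-1}o,yo]$ passes within $C$ of $o$ for all $x,y\in\cM$. There is $a_0\in\cB$ with $a_0^jxa_0^j\in\cN$ whenever $x\in\cM$ and $j\ge|x|$.
\end{enumerate}
\end{proposition}

We first build $\cM$ from the metric $d$ alone. We then keep only those cuts which every nearby metric respects.

\subsection{A free monoid}
For $m\ge m_0$ put
$$\cM_m=\{1\}\cup\{x\in\Gamma:\ xA\ne A,\ e(xA)\ge m,\ e(x^{-1}A)=-m\}.$$
A \emph{cut} of $x\in\cM_m\setminus\{1\}$ is a line $Y\ne A,xA$ with $Y(A,xA)\ge2m$. Let $\cA_m$ be the set of non-trivial elements of $\cM_m$ with no cut.

\begin{lemma}\label{free}
$\cM_m$ is a monoid, freely generated by $\cA_m$.
\end{lemma}

\begin{proof}
If $x,y\in\cM_m\setminus\{1\}$, then $A(x^{-1}A,yA)\ge2m$. So $xyA\ne A$, and \eqref{exact} gives $e(xyA)=e(xA)$ and $e((xy)^{-1}A)=e(y^{-1}A)$. Thus $xy\in\cM_m$, and $xA$ is a cut of $xy$.

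Conversely, let $Y$ be a cut of $z$. There is a unique $x$ with $xA=Y$ and $e(x^{-1}A)=-m$. By \eqref{exact}, $e(xA)=e(zA)\ge m$ and $e(z^{-1}xA)=e(z^{-1}A)=-m$. Also $e(x^{-1}zA)\ge m$, because $Y$ is a cut. So $x$ and $x^{-1}z$ lie in $\cM_m$. Hence cuts correspond bijectively to factorizations into two non-trivial elements. Each element has finitely many cuts, so $\cA_m$ generates.

Let $Y=xA$ and $Y'=x'A$ be distinct cuts of $z$, with $x,x'$ as above, and put $Z=zA$. One of $Y(A,Y')$ and $Y(Y',Z)$ is at least $m$. In the first case, \eqref{exact} gives $Y'(A,Y)=0$, so $Y'(Y,Z)\ge2m$, so $Y(Y',Z)=0$. Then $Y$ is a cut of $x'$. In the second case $Y'(Y,Z)=0$, so $Y'$ is a cut of $x$. Thus $x$ and $x'$ cannot both lie in $\cA_m$. The first letter of $z$ is therefore unique, and freeness follows.
\end{proof}

Fix $u\in\Gamma$ with $uA\ne A$. By Lemma \ref{projlemma}(3), for every $\gamma$ there are $f,f'\in\{1,u^{\pm1}\}$ such that $g=f\gamma f'$ has $|\pi(go)|$ and $|\pi(g^{-1}o)|$ uniformly bounded. For all but finitely many $\gamma$ we have $gA\ne A$. Then $e(gA)$ and $e(g^{-1}A)$ are bounded, and
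\begin{equation}\label{sharp}
\gamma^\sharp=w^{m-e(gA)}\,g\,w^{m+e(g^{-1}A)}\in\cM_m.
\end{equation}
So $\Gamma=F\cM_mF$ for a finite set $F$. Since $\cM_m$ is free on more than one letter, $h>0$.

\begin{lemma}\label{gap}
For each $m\ge m_0$ there is $\epsilon>0$ with $\sum_{a\in\cA_m}e^{-hL(a)+2\epsilon|a|}<\infty$.
\end{lemma}

\begin{proof}
For $s>h$, freeness and (A3) give
$$\infty>\sum_{x\in\cM_m}e^{-sL(x)}\ge\sum_N\Big(e^{-O(s)}\sum_{a\in\cA_m}e^{-sL(a)}\Big)^N.$$
Letting $s\downarrow h$, we see that $\sum_{\cA_m}e^{-hL}<\infty$ for every $m\ge m_0$.

Call an oriented preferred segment \emph{$K$-tame} if $\pi_Y(z')-\pi_Y(y')\le K$ for all $Y\in\bY$ and all points $y',z'$ lying in this order on it. Choose $D$ so that the $D$-balls about $\Gamma o$ cover $X$. Let $E_n$ be the set of $\gamma$ for which some $K$-tame segment of length in $[n,n+1]$ runs from $B(o,D)$ to $B(\gamma o,D)$. Put $Z_n=\sum_{E_n}e^{-hL}$. Subsegments of tame segments are tame, so (A3) gives $Z_{n+n'}\lesssim Z_nZ_{n'}$.

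For $\gamma\in E_n$, the element $g$ in \eqref{sharp} has $Y(A,gA)\le K/\lambda+O(1)$ for all $Y$. So if $m'$ is large in terms of $K$, the element $\gamma^\sharp\in\cM_{m'}$ has no cut. The first paragraph, applied to $m'$, shows that $\sum Z_n<\infty$. By submultiplicativity, $Z_n$ decays exponentially.

Now write $a\in\cA_m$ as $w^ib$, where $i\ge0$, $b\in\cA_m$ and $e(bA)=m$. By \eqref{edef}, $\pi_Y(bo)-\pi_Y(o)\le2\lambda m+2\Theta_1$ for every $Y$. By Lemma \ref{projlemma}(1), $[o,bo]$ is $K$-tame for some $K=K(m)$. By (A2) and (A3), $L(a)=L(w^i)+L(b)+O(1)$. Summing over $i$ and $b$ proves the lemma.
\end{proof}

Fix $m\ge m_0$ with $\lambda m\ge4CG+\Theta_1+8C$, and write $\cM=\cM_m$, $\cA=\cA_m$. For a word $x=a_1\cdots a_k$ put $c_i=a_1\cdots a_i$, $Y_i=c_iA$ and $\pi_i=\pi\circ c_i^{-1}$. By \eqref{edef},
\begin{equation}\label{sides}
\begin{aligned}
\pi_i&\le-4CG-8C&&\text{on }Y_{i'}\text{ if }i'<i,\\
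\pi_i&\ge4CG+8C&&\text{on }Y_{i'}\text{ if }i'>i.
\end{aligned}
\end{equation}
In particular $[o,xo]$ passes within $C$ of each $c_io$, and $|a_i|\ge8C$. Hence
\begin{equation}\label{add0}
L(x)=\sum L(a_i)+O(k),\qquad|x|\le\sum|a_i|\le2|x|.
\end{equation}

\subsection{Safe positions}
A $d_t$-geodesic could miss a gate next to a very long letter. We therefore discard such cuts. Fix $a_0\in\cA$ and a number $\nu\ge2|a_0|$, to be enlarged below. In $x=a_1\cdots a_k$, call the interval $(i,j]$ \emph{heavy} if
$$|a_{i+1}|+\dots+|a_j|>\nu(j-i).$$
A position $p\in\{0,\dots,k\}$ is \emph{safe} if it is not an endpoint of a heavy interval.

\begin{lemma}\label{gates}
After shrinking $T$, the following holds for all $x\in\cM$ and $t\in T$. The segment $[o,xo]_t$ crosses, one after another, the gates $c_p$ of all the safe positions $0<p<k$.
\end{lemma}

\begin{proof}
List the points $c_iA(4Cj)$, for $0<i<k$ and $|j|\le G$, in lexicographic order as $\mu_1,\dots,\mu_{N-1}$. Put $\mu_0=o$ and $\mu_N=xo$. The \emph{wall} of $c_iA(4Cj)$ is the set $\{\pi_i=4Cj\}$. By \eqref{sides} and Lemma \ref{projlemma}(3), every point on a wall with index $i$ satisfies
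$$\pi_{i+1}\le-4CG-5C,\qquad\pi_{i-1}\ge4CG+5C.$$
By the intermediate value theorem, there are points $o=q_0,q_1,\dots,q_N=xo$, in this order on $[o,xo]_t$, with $q_l$ on the wall of $\mu_l$ for $0<l<N$.

Put $r_l=d(q_l,\mu_l)$ and $\delta_l=d(\mu_{l-1},\mu_l)$. By (A2), the $d$-geodesic $[q_{l-1},q_l]$ contains a point $p$ within $2C$ of $\mu_{l-1}$. By (A2) again, $[p,q_l]$ contains a point within $2C$ of $\mu_l$. Hence
\begin{equation}\label{link}
d(q_{l-1},q_l)\ge r_{l-1}+\delta_l+r_l-8C.
\end{equation}

Suppose that $r_l>R$ for some $\mu_l$ belonging to a safe position $p$. Since $r_0=r_N=0$, there are $\alpha<l<\beta$ with $r_\alpha,r_\beta\le R$ and $r_j>R$ for $\alpha<j<\beta$. The letters traversed between $\mu_\alpha$ and $\mu_\beta$ form an interval ending at $p$ followed by an interval starting at $p$, either of which may be empty. Neither is heavy, so
$$\sum_{\alpha<j\le\beta}\delta_j\le(\nu+8CG)(\beta-\alpha).$$
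The $q_j$ lie in order on a $d_t$-geodesic. So, given $\eta>0$, (A1) lets us shrink $T$ until
$$\sum_{\alpha<j\le\beta}d(q_{j-1},q_j)\le(1+\eta)\,d(q_\alpha,q_\beta)\le(1+\eta)\Big(r_\alpha+r_\beta+\sum_{\alpha<j\le\beta}\delta_j\Big).$$
Comparing with \eqref{link}, and using $\beta-\alpha\ge2$, we get
$$\beta-\alpha\le2R(\beta-\alpha-1)-8C(\beta-\alpha)\le\eta(R+\nu+8CG)(\beta-\alpha).$$
This is impossible when $\eta(R+\nu+8CG)<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{code}]
Let $\cN$ be the set of words in $\cM$ whose first and last positions are safe. Let $\cH$ be the set of non-empty words with no safe interior position, and put $\cB=\cN\cap\cH$.

A product of two words of $\cN$ lies in $\cN$, and the junction is safe. Next, suppose that a heavy interval contains a safe position in its interior. The two parts into which this position divides it would both fail to be heavy, which is impossible. So if we cut a word at some of its safe positions, an interior position of a piece is safe in that piece exactly when it is safe in the word. It follows that cutting a word of $\cN$ at all its safe positions gives its unique factorization into elements of $\cB$. With Lemma \ref{gates}, this proves (1).

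If $x\in\cH$ has $k$ letters, then heavy intervals cover at least $(k-1)/2$ of them. Passing to a subcover of multiplicity at most two gives $\sum|a_i|\ge\nu(k-1)/4$. By \eqref{add0},
$$\sum_{x\in\cH}e^{-hL(x)+\epsilon|x|}\le\sum_{k\ge1}e^{O(k)-\epsilon\nu(k-1)/4}\Big(\sum_{a\in\cA}e^{-hL(a)+2\epsilon|a|}\Big)^k.$$
The $O(k)$ term does not depend on $\nu$. By Lemma \ref{gap}, the series converges for large $\nu$. We fix such a $\nu$ before shrinking $T$. This proves (2).

For (3), use $\Gamma=F\cM F$ and cut a word of $\cM$ at its first and last safe interior positions, if it has any. The estimate on $L_t$ follows from Lemma \ref{gates} and (A3). Finally, (4) follows from \eqref{sides}, \eqref{add0} and $\nu\ge2|a_0|\ge4$.
\end{proof}

\section{Regularity of entropy and the pressure form}\label{thermo}

We now assume (A1)--(A5), and apply Proposition \ref{code} with the integer $G$ of (A5). To treat entropy and intersection together, let $z=(t,u,\beta)$ range over a small box $Q$ about $(t_0,t_0,0)$. Put $L_z=L_t+\beta L_u$, and let $h(z)$ be its critical exponent. By (A3) and (A4), $h(z)$ is continuous.

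\subsection{The roof function}
Since $\cB$ is gated, (A3) gives, for $x,y\in\cN$ and $b_i\in\cB$,
\begin{equation}\label{add}
L_z(xy)=L_z(x)+L_z(y)+O(1),\qquad L_z(b_1\cdots b_N)\ge cN-O(1).
\end{equation}
By Proposition \ref{code}(2) and (A4), if $Q$ is small there is a compact interval, containing $h(Q)$ in its interior, on which
\begin{equation}\label{tail}
\sum_{x\in\cH,\ |x|\ge n}e^{-sL_z(x)}\lesssim e^{-cn}.
\end{equation}
By Proposition \ref{code}(3), $h(z)$ is then also the critical exponent of $\cN$.

For $\omega\in\cB^{\mathbb N}$ put $\Phi_1(\omega)=L_z(\omega_1)$ and, for $k\ge2$,
\begin{align*}
\Phi_k(\omega)={}&L_z(\omega_1\cdots\omega_k)-L_z(\omega_2\cdots\omega_k)\\
&-L_z(\omega_1\cdots\omega_{k-1})+L_z(\omega_2\cdots\omega_{k-1}).
\end{align*}
By (A5), $|\Phi_k|\lesssim\theta^k$ for $k\ge2$. The \emph{roof function} is
$$\tau_z(\omega)=\sum_k\Phi_k(\omega)=\lim_{k\to\infty}\big(L_z(\omega_1\cdots\omega_k)-L_z(\omega_2\cdots\omega_k)\big).$$
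By \eqref{add}, $S_N\tau_z(\omega)=L_z(\omega_1\cdots\omega_N)+O(1)$. So the period of $\tau_z$ on the periodic sequence $x^\infty$ is the translation length
$$\ell_z(x)=\lim_{j\to\infty}L_z(x^j)/j.$$

Put $W_k(\omega)=\sum_{i\le k}(1+|\omega_i|)$. Combining (A4), (A5) and \eqref{interp}, we obtain exponents $N_j'$ with
\begin{equation}\label{deriv}
\|z\mapsto\Phi_k(\omega)\|_{C^j}\lesssim\theta^{k/2}\,W_k(\omega)^{N_j'}.
\end{equation}

\subsection{Smoothness}

\begin{proposition}\label{abstract}
Under {\rm(A1)--(A5)}, the conclusions of Theorem \ref{smooth} hold near $t_0$.
\end{proposition}

\begin{proof}
Let $\cB_n=\{b\in\cB:|b|\le n\}$ for large $n$, let $P_n$ be the pressure on $\cB_n^{\mathbb N}$, and put $\vartheta=\theta^{1/4}$. The seminorm $|\tau_z|_\vartheta$ is bounded independently of $n$. By \eqref{deriv}, $z\mapsto\tau_z$ is a smooth map into the H\"older functions on $\cB_n^{\mathbb N}$, and each of its derivatives has norm at most polynomial in $n$.

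Let $h_n(z)\le h(z)$ be the critical exponent of the monoid generated by $\cB_n$. It is the zero of $s\mapsto P_n(-s\tau_z)$. By \eqref{add}, this function has derivative at most $-c$. By Lemma \ref{uniform}(3) and Cauchy's estimates, each derivative of $P_n$ at $-h_n(z)\tau_z$ is bounded independently of $n$. Implicit differentiation shows that $h_n$ is smooth, and that
\begin{equation}\label{poly}
\|h_n\|_{C^j}\text{ is at most polynomial in }n\text{, for each }j.
\end{equation}

Next we compare $h_n$ with $h$. In a word of length $N$ in $\cB$, replace each letter $b\notin\cB_n$ by $a_0$. By \eqref{add}, each replacement changes $L_z$ by $-L_z(b)+O(1)$. So \eqref{tail} gives
$$\sum_{x\in\cB^N}e^{-sL_z(x)}\le\big(1+O(e^{-cn})\big)^N\sum_{x\in\cB_n^N}e^{-sL_z(x)}.$$
For $s$ just below $h(z)$, the left side is not summable in $N$. Hence $P_n(-h(z)\tau_z)\ge-O(e^{-cn})$, and therefore
\begin{equation}\label{expo}
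0\le h(z)-h_n(z)\lesssim e^{-cn}.
\end{equation}
By \eqref{interp}, \eqref{poly} and \eqref{expo}, $\sum_n\|h_{n+1}-h_n\|_{C^j}<\infty$ for every $j$. Thus $h$ is $C^\infty$ on $Q$, and $h_n\to h$ together with all derivatives.

Put $I=-\partial_\beta\log h(t,u,\beta)|_{\beta=0}$. We check that this is the intersection. The Gibbs property and the ergodic theorem on $\cB_n^{\mathbb N}$ give $\liminf r^{-1}\log\#B_t(r)\ge h_n(t)$. So $\#B_t(r)=e^{(h(t)+o(1))r}$. Fix $\eta>0$. If $\gamma\in B_t(r)$ has $L_u(\gamma)\le(I-\eta)L_t(\gamma)$ and $\beta>0$ is small, then $L_z(\gamma)\le(1+\beta(I-\eta))r$. The number of such $\gamma$ grows at exponential rate at most
$$h(t,u,\beta)\big(1+\beta(I-\eta)\big)=h(t)\big(1-\beta\eta+o(\beta)\big)<h(t).$$
Taking $\beta<0$ deals in the same way with $L_u\ge(I+\eta)L_t$. As $L_u/L_t$ is bounded on the sets $B_t(r)$, the limit defining $I(t,u)$ exists and equals $I$. So $I$ and $J$ are smooth.

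Define $I_n$ and $J_n$ from $h_n$ by the same formulas. Let $\mu_n$ be the equilibrium state of $-h_n(t)\tau_t$ on $\cB_n^{\mathbb N}$. Implicit differentiation gives
\begin{equation}\label{Jn}
J_n(t,u)=\frac{h_n(u)\int\tau_u\,d\mu_n}{h_n(t)\int\tau_t\,d\mu_n}.
\end{equation}
This is at least $1$ by the variational principle. Since $J_n\to J$, we get $J\ge1$.
\end{proof}

\subsection{The degeneracy criterion}
The following is the analogue of the criterion used in \cite{BCKM}.

\begin{proposition}\label{criterion}
A tangent vector $v$ at $t_0$ satisfies $\PP(v,v)=0$ if and only if $\mathrm D_v\big(h\,\ell(x)\big)=0$ for all $x\in\cN$.
\end{proposition}

\begin{proof}
Put $\psi_n=\mathrm D_v(h_n\tau)$. Differentiating $P_n(-h_n(u)\tau_u)=0$ once gives $\int\psi_n\,d\mu_n=0$. Differentiating twice and using \eqref{Jn} gives
\begin{equation}\label{varform}
\PP(v,v)=\lim_{n\to\infty}\frac{\Var(\psi_n,\mu_n)}{h_n(t_0)\int\tau\,d\mu_n},
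\end{equation}
where $\Var$ is the asymptotic variance.

Suppose that all the $\mathrm D_v(h\ell(x))$ vanish. By Liv\v sic's theorem, $\psi_n$ is cohomologous to a multiple of $\tau$. It has mean zero, so it is a coboundary. Hence $\PP(v,v)=0$.

Conversely, suppose that $\mathrm D_v(h\ell(x))\ne0$ for a word $x$ with $p$ letters. All constants below are independent of $n$. Let $\cL$ be the normalized transfer operator of $-h_n(t_0)\tau$. By Lemma \ref{uniform}(1), its weights satisfy $e^{g(b\omega)}\asymp e^{-h_n(t_0)L(b)}$. By \eqref{tail}, every moment of $|b|$ with respect to these weights is bounded. In particular the denominators in \eqref{varform} are bounded.

By \eqref{deriv}, $\psi_n=\sum_k\Psi_k$, where $\Psi_k$ depends on the first $k$ letters and $|\Psi_k|\lesssim\theta^{k/2}W_k^N$ for a fixed $N$. Put
$$\mathcal V=\sum_k\theta^{k/4}W_k^N,\qquad U=\sum_{j\ge1}\cL^j\psi_n=\sum_k\sum_{j\ge1}\Big(\cL^j\Psi_k-\int\Psi_k\,d\mu_n\Big).$$
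The moment bounds give
$$\int\mathcal V\,d\mu_n\lesssim1,\qquad|\cL^j\Psi_k|\lesssim\theta^{k/2}W_k^N\ \ (j<k),\qquad\|\cL^k\Psi_k\|\lesssim\theta^{k/2}k^N.$$
Applying Lemma \ref{uniform}(2) to the terms with $j\ge k$, we conclude that $|U|\lesssim\mathcal V$.

The function $\chi=\psi_n+U-U\circ\sigma$ satisfies $\cL\chi=0$. So the functions $\chi\circ\sigma^i$ are orthogonal, and
$$\int(S_q\chi)^2\,d\mu_n=q\Var(\psi_n,\mu_n)\quad\text{for all }q.$$
Take $q=lp$. For $0\le i\le q$ we have $W_k(\sigma^i(x^l\omega))\lesssim W_k(\omega)$, with a constant depending on $x$ but not on $l$. Comparing $x^l\omega$ with $x^\infty$ term by term gives
$$\big|S_q\chi(x^l\omega)-l\,\mathrm D_v(h_n\ell(x))\big|\lesssim\mathcal V(\omega),$$
again uniformly in $l$. The function $\mathcal V$ is bounded by a fixed constant on a set $E$ with $\mu_n(E)\ge1/2$. Also $\mathrm D_v(h_n\ell(x))\to\mathrm D_v(h\ell(x))\ne0$. So we can fix $l$ such that $|S_q\chi|\ge1$ on $x^lE$ for all large $n$. The measure of $x^lE$ is bounded below independently of $n$. By \eqref{varform}, $\PP(v,v)>0$.
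\end{proof}

\section{Nonpositive curvature}\label{riem}

Let $d_t$ be the distance of $g_t$ on $X$, and put $L_t(\gamma)=d_t(o,\gamma o)$. Then (A1) and (A3) are clear.

The metric $g_{t_0}$ has a closed geodesic of rank one \cite[Ch.~III]{Ballmann}. Let $A$ be a lift and $\pi$ the nearest point projection to $A$. By the flat strip theorem, $A$ is parallel to no other geodesic. So it is the only axis of each non-trivial power of $w$. The last assertion of (A2) is the contraction property of rank one axes, see \cite[Thm.~5.4 and \S3]{BF}.

\begin{lemma}
Property {\rm(A4)} holds.
\end{lemma}

\begin{proof}
The Lipschitz estimate follows by comparing lengths of paths. Fix $t_1\in T$ and $\gamma\ne1$. Let $c:[0,l]\to X$ be the unit speed $g_{t_1}$-geodesic from $o$ to $\gamma o$, and choose a parallel orthonormal frame along it. The number $l$ is bounded below. For $t$ near $t_1$, write the $g_t$-geodesic with the same endpoints, parametrized by $[0,l]$, as $c_t(s)=\exp_{c(s)}U_t(s)$. There are no conjugate points, so $U_t$ is smooth in $t$.

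In the frame, the geodesic equation reads $U''=\mathcal F(s,t,U,U')$. The function $\mathcal F$ depends on $s$, $c$ and $t_1$ only through $t_1$ and a point of the compact frame bundle of $M$. So each derivative of $\mathcal F$ in $(t,U,U')$ at $(t_1,0,0)$ is uniformly bounded. The linearized equation is the Jacobi equation. Hence $U_\alpha=\partial_t^\alpha U_t|_{t=t_1}$ satisfies
$$U_\alpha''+\mathcal RU_\alpha=F_\alpha,\qquad U_\alpha(0)=U_\alpha(l)=0.$$
Here $\mathcal R\le0$ is the curvature operator along $c$, and $F_\alpha$ is a polynomial, with bounded coefficients, in the $U_{\alpha'}$ and $U_{\alpha'}'$ of lower order.

Since $\mathcal R\le0$, we have $|U_\alpha|''\ge-|F_\alpha|$ wherever $U_\alpha\ne0$. So $\sup|U_\alpha|\le l^2\sup|F_\alpha|$. The equation then bounds $U_\alpha''$, and hence $U_\alpha'$. By induction, $U_\alpha$ and $U_\alpha'$ are bounded by polynomials in $l$. The same then holds for all derivatives at $t_1$ of
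$$L_t(\gamma)=\Big(l\int_0^lg_t(c_t',c_t')\,ds\Big)^{1/2}.\qedhere$$
\end{proof}

\begin{lemma}\label{jacobi}
There is $s_0\ge1$ such that the following holds if $G$ is large and $t$ is near $t_0$. Let $c$ be a unit speed $g_t$-geodesic with $d_t(c(0),o)\le6R$ which passes within $d_t$-distance $6R$ of $A(4Cj)$ for all $|j|\le G$. Then every perpendicular Jacobi field $U$ along $c$ satisfies
$$|U(0)|\le\tfrac12\max\big(|U(-s_0)|,|U(s_0)|\big).$$
\end{lemma}

\begin{proof}
Norms of Jacobi fields are convex, and bounded Jacobi fields are parallel. So $A$ has no non-zero bounded perpendicular Jacobi field. By periodicity and compactness, there is $s_0$ for which the inequality holds with $1/3$ in place of $1/2$, centered at any point of $A$.

Suppose the lemma fails along a sequence with $G\to\infty$ and $t\to t_0$. A subsequence of the geodesics converges to a $g_{t_0}$-geodesic at bounded distance from $A$, and hence to $A$. The normalized Jacobi fields converge too, which contradicts the choice of $s_0$.
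\end{proof}

\begin{lemma}
Property {\rm(A5)} holds.
\end{lemma}

\begin{proof}
Take $G$ as in Lemma \ref{jacobi} and large compared with $s_0+R$. Assume that $d/2\le d_t\le2d$. For $n<5$ the estimate follows from (A3), so let $n\ge5$. Let $c_1,\dots,c_{n-1}$ be the proper prefixes of $x$. Let $B_1$ and $B_2$ be the $d_t$-balls of radius $2R$ about $c_1o$ and $c_{n-1}o$. The four geodesics from $y^{-1}o$ or $y'^{-1}o$ to $xzo$ or $xz'o$ all cross the gates $c_i$ in succession. In particular they meet $B_1$ and then $B_2$.

By convexity, every geodesic $c:[0,l]\to X$ from $B_1$ to $B_2$ stays within $4R$ of a subsegment of one of these four. So Lemma \ref{jacobi} applies on $n-3$ disjoint subintervals $[s_i-s_0,s_i+s_0]$ of $[0,l]$. If $U$ is a perpendicular Jacobi field with $U(0)=0$, then $|U|$ is convex and non-decreasing, and it at least doubles on each subinterval. Hence $|U'(0)|\le2^{3-n}|U(l)|$. This says that the mixed second derivative of $d_t$ has norm at most $2^{3-n}$ on $B_1\times B_2$. Integrating,
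\begin{equation}\label{mixed}
|d_t(p,q)+d_t(p',q')-d_t(p,q')-d_t(p',q)|\lesssim2^{-n}
\end{equation}
for all $p,p'\in B_1$ and $q,q'\in B_2$.

Choose such $p,q$ on $[y'^{-1}o,xzo]_t$ and $p',q'$ on $[y^{-1}o,xz'o]_t$. Replace the subsegments $[p,q]_t$ and $[p',q']_t$ by $[p,q']_t$ and $[p',q]_t$. By \eqref{mixed} and the triangle inequality,
$$L_t(y'xz')+L_t(yxz)\le L_t(y'xz)+L_t(yxz')+O(2^{-n}).$$
Exchanging $y$ and $y'$ gives the opposite inequality.
\end{proof}

Proposition \ref{abstract} now proves Theorem \ref{smooth} in case (R), and with it Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{xray}]
Take $t_0=t$. For a unit speed closed geodesic $c$, put
$$\mathcal I(c)=\int_c\Big(\tfrac12\dot g(c',c')+\frac{\mathrm D_vh}{h(t_0)}\Big).$$
Let $x\in\cN\setminus\{1\}$. A limit of the segments $[x^{-j}o,x^jo]$ is parallel to every axis of $x$, and has rank one by Lemma \ref{jacobi}. So it is the unique axis of $x$. The corresponding closed geodesic $c_x$ is non-degenerate, and the first variation formula gives $\mathrm D_v(h\ell(x))=h(t_0)\mathcal I(c_x)$. By Proposition \ref{criterion}, $\PP(v,v)=0$ if and only if $\mathcal I(c_x)=0$ for all such $x$.

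It remains to show that this forces $\mathcal I(c)=0$ for every rank one closed geodesic $c$. Let $\gamma$ represent $c$. By Proposition \ref{code}(4), there are $f_i,f_i'\in F$ and an integer $k$ such that
$$x_i=a_0^{ki}\,f_i\gamma^if_i'\,a_0^{ki}\in\cN\quad\text{for all }i\ge1.$$
By the same statement, the axis of $x_i$ passes within $C$ of $o$, $a_0^{ki}o$, $a_0^{ki}f_i\gamma^if_i'o$ and $x_io$. By convexity, one period of this axis stays a bounded distance from three long segments, which lie on lifts of $c_{a_0}$, $c$ and $c_{a_0}$. These lifts have no parallels. So for each $\eta>0$, compactness shows that the axis is $\eta$-close to these segments in the unit tangent bundle, except for a time bounded independently of $i$. Therefore
$$0=\mathcal I(c_{x_i})=2ki\,\mathcal I(c_{a_0})+i\,\mathcal I(c)+o(i)=i\,\mathcal I(c)+o(i).\qedhere$$
\end{proof}

\section{Convex projective structures}\label{proj}

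We use two known facts about a closed rank one convex projective manifold $\Omega/\Gamma$.
\begin{itemize}
\item $\Gamma$ is strongly irreducible, and it is Zariski dense in $\mathsf{PGL}(V)$ unless $\Omega$ is an ellipsoid (Benoist \cite{Benoist2}).
\item $\Gamma$ contains a biproximal element whose attracting and repelling points $x^\pm$ are $C^1$ points of $\partial\Omega$ and lie on no segment in $\partial\Omega$ (Zimmer \cite{Zimmer}; see also \cite{Islam,Blayac}).
\end{itemize}

\subsection{Verifying the hypotheses}
Let $d_t$ be the Hilbert metric of $\Omega_t$, pulled back to $X$ by $D_t$. The preferred geodesics are the projective segments. We identify $X$ with $\Omega=\Omega_{t_0}$.

\emph{Property} (A1). Let $\cC'$ be a limit of the closed cones $\overline{\cC_t}$ as $t\to t_0$. It is $\rho_{t_0}$-invariant and contains $\cC_{t_0}$. By irreducibility it contains no line. So $\Gamma$ acts properly on the interior $\Omega'$ of its projectivization. Every point of $\Omega$ lies within bounded $\Omega'$-distance of $\Gamma o$. A point of $\partial\Omega\cap\Omega'$ would therefore contradict properness. So $\Omega'=\Omega$, and $\Omega_t\to\Omega$. The Hilbert norms then converge uniformly on a compact fundamental domain, which gives (A1).

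\emph{Property} (A2). Let $A$ be the line from $x^-$ to $x^+$, and let $w$ generate its stabilizer, with attracting point $x^+$. Positive powers of $w$ attract all of $\Omega$ to $x^+$, and negative powers attract it to $x^-$. So they preserve no other translate of $A$.

Let $f^\pm\ge0$ be the supporting functionals at $x^\pm$. Each vanishes at only one point of $\overline\Omega$. Suitably normalized, $\pi=\frac12\log(f^-/f^+)$ is $1$-Lipschitz, equivariant, and satisfies $\pi(A(s))=s$. If $\pi(y)\to-\infty$ and $\pi(z)\to+\infty$, then $y\to x^-$ and $z\to x^+$, so $[y,z]$ converges to $A$. By equivariance, this gives (A2).

\emph{Property} (A3). Choose $\xi\in\cC_{t_0}$ over $o$, and $f$ in the interior of the dual cone, with $f(\xi)=1$. For $t$ near $t_0$ and $g=\rho_t(\gamma)$, we have $f(g\xi)\asymp\|g\xi\|\asymp\|g\|$. The Hilbert distance from $[\xi]$ to $[g\xi]$ is $\frac12\log(\alpha\alpha')$, where $\alpha$ and $\alpha'$ are the least numbers with $\alpha\xi-g\xi\in\overline{\cC_t}$ and $\alpha'\xi-g^{-1}\xi\in\overline{\cC_t}$. Hence
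\begin{equation}\label{hilb}
d_t(o,\gamma o)=\tfrac12\log\big(\|\rho_t(\gamma)\|\,\|\rho_t(\gamma)^{-1}\|\big)+O(1).
\end{equation}
After a bounded change, we may therefore take $L_t$ to be
$$L^+_t(\gamma)=\log f(\rho_t(\gamma)\xi)\qquad\text{or}\qquad\tfrac12\big(L_t^+(\gamma)+L_t^+(\gamma^{-1})\big)$$
in cases ($\omega_1$) and ($\omega_H$) respectively. Both norms in \eqref{hilb} are submultiplicative. So when $d_t$ is almost additive, each of them is almost multiplicative. With $\|g^{-1}\|\le\|g\|^{\dim V-1}$, this gives (A3).

\emph{Property} (A4). Fix $t$. Following $[o,\gamma o]_t$, write $\gamma=s_1\cdots s_n$, where $n\lesssim|\gamma|$, the $s_i$ lie in a fixed finite set, and the partial products lie in order within bounded distance of the segment. A derivative of order $j$ of $\rho_t(\gamma)$ is a sum of at most $n^j$ products, in each of which at most $j$ factors are differentiated. The remaining factors form at most $j+1$ blocks. By (A3), the product of the norms of these blocks is $\lesssim\|\rho_t(\gamma)\|$. So derivatives of order $j$ of $L_t^+(\gamma)$ are $O(n^j)$.

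\emph{Property} (A5). Let $p=x^+\otimes f^-$ be the leading spectral projection of $\rho_{t_0}(w)$. We claim that if $G$ is large, $t$ is near $t_0$, and $b$ belongs to a set which is $G$-gated at $t$, then $\rho_t(b)/\|\rho_t(b)\|$ is as close as we wish to $p/\|p\|$.

The segment $[b^{-1}o,bo]_t$ passes near $A(-4CG)$, $o$ and $A(4CG)$, in this order. The points $x^\pm$ are extremal, so the $R$-balls about $A(\pm4CG)$ shrink to them as $G\to\infty$. Consider a sequence with $G\to\infty$ and $t\to t_0$ sufficiently fast. Then $D_t(b^{\pm1}o)\to x^\pm$. Let $q$ and $q'$ be subsequential limits of the normalized matrices of $b$ and $b^{-1}$. Since $q\xi$ lies on the extremal ray $x^+$, and $q$ preserves the closed cone, $q=x^+\otimes\varphi$ for some $\varphi\ge0$ on $\cC_{t_0}$. Since $qq'=0$ and $q'\xi$ spans $x^-$, we have $\varphi(x^-)=0$. As $x^-$ is a $C^1$ point, $\varphi$ is a multiple of $f^-$. This proves the claim.

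Choose a narrow open convex cone $\mathcal U$ about $x^+$ on which $f$ and $f^-$ are positive, and a closed subcone $\mathcal U'$ about $x^+$ in its interior. By the claim, we can arrange that every $\rho_t(b)$ maps $\mathcal U\cup\{\xi\}$ into $\mathcal U'$. By Birkhoff's theorem, these maps contract the Hilbert metric of $\mathcal U$ by a uniform factor $\theta<1$. So, for $n\ge1$, the vectors $\rho_t(xz)\xi$ and $\rho_t(xz')\xi$ are $O(\theta^n)$ apart in that metric. The functionals $f\circ\rho_t(y)$ and $f\circ\rho_t(y')$ are positive on $\mathcal U$. The logarithm of the cross ratio of these vectors and functionals is therefore $O(\theta^n)$. This is (A5) for $L^+_t$. The same argument at $x^-$ treats $L_t^+(\gamma^{-1})$.

\smallskip

Proposition \ref{abstract} now completes the proof of Theorem \ref{smooth}. The last argument also shows that every non-trivial element of $\cN$ is biproximal, with positive extreme eigenvalues.

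\subsection{Non-degeneracy}

\begin{proof}[Proof of Theorem \ref{nondeg}]
Take $t_0=t$, and write a dot for $\mathrm D_v$. Let $\varrho_t=\rho_t$ in case ($\omega_1$). Let $\varrho_t=\mathrm{Ad}\circ\rho_t$, acting on $\mathfrak{sl}(V)$, in case ($\omega_H$). For $x\in\cN\setminus\{1\}$, the matrix $\varrho_t(x)$ is proximal. Its leading eigenvalue $\Lambda(x)$ is $e^{\ell_t(x)}$ or $e^{2\ell_t(x)}$, respectively.

By Proposition \ref{code}(4), $\Gamma$ is a finite union of cosets of conjugates of $\langle\cN\rangle$. So $\langle\cN\rangle$ has finite index, by B.~H.~Neumann's lemma. Our hypotheses then imply that $\varrho_{t_0}(\cN)$ acts irreducibly.

If $[v]=0$, then all the $\dot\ell(x)$ vanish. Hence every $\dot h_n$ vanishes, so $\dot h=0$, and $\PP(v,v)=0$ by Proposition \ref{criterion}.

Conversely, suppose that $\PP(v,v)=0$. By Proposition \ref{criterion},
$$\mathrm D_v\log\Lambda(x)=K\log\Lambda(x)\quad\text{for all }x\in\cN,\qquad\text{where }K=-\dot h/h.$$
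Let $p_t$ be the leading spectral projection of $\varrho_t(a_0)$, and put $B(x)=\operatorname{tr}(p_t\varrho_t(x))$. The matrices $\varrho_t(a_0^nx)/\Lambda(a_0)^n$ converge in $C^1$ to $p_t\varrho_t(x)$. By \eqref{add}, their leading eigenvalues are comparable to $\Lambda(x)$. So $B(x)\asymp\Lambda(x)$, and $\Lambda(a_0^nx)/\Lambda(a_0)^n\to B(x)$ in $C^1$. Therefore
\begin{equation}\label{logtype}
\dot B(x)=K\,B(x)\log B(x)\quad\text{for all }x\in\cN.
\end{equation}

We first show that $K=0$. Fix $x,y\in\cN$. At $t_0$,
$$B(xa_0^my)=\alpha\Lambda(a_0)^m(1+\varepsilon_m),\qquad\alpha=\operatorname{tr}\big(p\varrho(x)p\varrho(y)\big)>0,$$
where $\varepsilon_m$ is an exponential polynomial in $m$ whose frequencies have modulus less than $1$. The sequence $\dot B(xa_0^my)$ is also an exponential polynomial. If $K\ne0$, then \eqref{logtype} shows that $(1+\varepsilon_m)\log(1+\varepsilon_m)$ is one too. By Lemma \ref{exppoly}, $\varepsilon_0=0$. That is,
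$$\operatorname{tr}\big(p\varrho(x)\varrho(y)\big)=\operatorname{tr}\big(p\varrho(x)p\varrho(y)\big)\quad\text{for all }x,y\in\cN.$$
Irreducibility then forces the rank one projection $p$ to be the identity, which is absurd.

So $K=0$ and $\dot B(x)=0$ on $\cN$. Write $p_t=\zeta_t\otimes\varphi_t$. Choose $x_i,y_j\in\cN$ so that the covectors $\varphi_t\circ\varrho_t(x_i)$ and the vectors $\varrho_t(y_j)\zeta_t$ are bases near $t_0$. Let $H_t(x)$ be the matrix with entries $B(x_ixy_j)$. Then $H_t(1)^{-1}H_t(x)$ is the matrix of $\varrho_t(x)$ in the basis $\varrho_t(y_j)\zeta_t$, and its derivative along $v$ is zero.

The derivative cocycle of $\varrho_t$ is thus a coboundary on $\langle\cN\rangle$. Restriction to a finite index subgroup is injective on cohomology with real coefficients, so it is a coboundary on $\Gamma$. Finally, $\mathfrak{sl}(V)$ is a direct summand of both $\operatorname{End}(V)$ and $\operatorname{End}(\mathfrak{sl}(V))$. Hence $[v]=0$.
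\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{uniform}]
Suppose that $\omega$ and $\omega'$ agree in $k\ge0$ places. Then $|S_j\phi(x\omega)-S_j\phi(x\omega')|\lesssim\vartheta^k$ for every word $x$ of length $j$. So the logarithm of the leading eigenfunction of the transfer operator of $\phi$ has $k$-th variation $O(\vartheta^k)$ for all $k\ge0$. This gives (1).

In turn, the probability vectors $(e^{S_jg(x\omega)})_x$ and $(e^{S_jg(x\omega')})_x$ have ratios at most $e^{B_1\vartheta^k}$, for a uniform $B_1$. Let $\psi$ be real, and put $[\psi]=\sup_{k\ge0}\vartheta^{-k}\operatorname{var}_k\psi$. For a uniform $B_2$,
\begin{align*}
\osc\cL^j\psi&\le(1-e^{-B_1})\osc\psi+\vartheta^j[\psi],\\
[\cL^j\psi]&\le B_2\osc\psi+\vartheta^j[\psi].
\end{align*}
Put $\eta=e^{-B_1}/(2B_2)$, and choose $j$ with $\vartheta^j(1+\eta)\le\eta/2$. Then $\cL^j$ contracts $\osc\psi+\eta[\psi]$ by the factor $1-e^{-B_1}/2$. This gives (2).

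By (2), the resolvent of $\cL$ is uniformly bounded on a fixed small circle about $1$, and on a fixed circle about $0$ of radius less than $1$. For $\|\psi\|\le1$, the operator $\cL(e^\psi\,\cdot)$ depends holomorphically on $\psi$ and differs from $\cL$ by $O(\|\psi\|)$. So on a ball of uniform radius it has a simple dominant eigenvalue near $1$, which is holomorphic in $\psi$. For real $\psi$ this eigenvalue is $e^{P(\phi+\psi)-P(\phi)}$, which gives (3).
\end{proof}

An \emph{exponential polynomial} is a finite sum of terms $q(m)\mu^m$, where $q$ is a polynomial and the \emph{frequency} $\mu$ is a non-zero complex number.

\begin{lemma}\label{exppoly}
Let $\varepsilon_m$ and $y_m$ be exponential polynomials, and suppose that all frequencies of $\varepsilon$ have modulus less than $1$. If $y_m=(1+\varepsilon_m)\log(1+\varepsilon_m)$ for all large $m$, then $\varepsilon_0=0$.
\end{lemma}

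\begin{proof}
Restricting $m$ to the multiples of a fixed integer, we may assume that the frequencies generate a free abelian group. Choose a logarithm on this group which is a homomorphism. This extends $\varepsilon$ and $y$ to entire functions of exponential type.

For large real $z$, expand $(1+\varepsilon)\log(1+\varepsilon)-y$ as an absolutely convergent series $\sum_\mu q_\mu(z)\mu^z$. Only finitely many $\mu$ exceed any given positive modulus. A non-zero exponential polynomial whose frequencies all have modulus $r$ is not $O(r'^m)$ for any $r'<r$. Since the series vanishes at large integers, every $q_\mu$ is zero.

So $y=(1+\varepsilon)\log(1+\varepsilon)$ for large real $z$. This identity persists under analytic continuation. Going around a zero of $1+\varepsilon$ would change the right side but not the left, so there are no zeros. By Hadamard's theorem, $1+\varepsilon=e^{\alpha+\beta z}$. It tends to $1$ along the positive real axis, so $\varepsilon\equiv0$.
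\end{proof}

\end{document}
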